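\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}

\newcommand{\vep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\E}{\mathsf{E}}
\newcommand{\p}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\uB}{\underline{\mathcal{B}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\TV}{\mathrm{TV}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\title{Two-stage data segmentation with exact minimax constants for an arbitrary unknown error distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

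\begin{document}
\maketitle

\begin{abstract}
We study the estimation of the number and the locations of multiscale change points when the errors are i.i.d.\ with an unknown distribution $F$. No moment, smoothness or shape condition is imposed. For every $F$ we determine the threshold at which the change points can be counted, including its constant, and we show that ignorance of $F$ does not move it. For vanishing jumps $d$ at spacing $\delta$ the threshold is $d^2\delta=16\cI^{-1}\log(n/\delta)$, where $\cI$ is the Fisher information. For jumps of fixed size it is given by a variational formula, which we evaluate for symmetric, log-concave and log-convex laws. We also construct a polynomial-time two-stage procedure for multiscale signals. It locates $q$ change points at the rate $\log q$ for every $F$, with the optimal constant when they are well separated. This sharpens the theorem of Cho and Kirch for independent errors and replaces its polynomial rates under heavy tails by logarithmic ones.
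\end{abstract}

\section{Introduction}

A data segmentation method is judged by how weak the changes may be if it is to find the right number of them, and by how close its estimators then come to the true locations. For Gaussian noise both questions have been studied in great detail. In applications, however, the noise distribution is seldom known.

\citet{ck} analyse a two-stage method, localised pruning of moving sum candidates, under general conditions on the errors. Consider $n$ observations with $q$ change points $\theta_j$, jumps $d_j$ and spacings $\delta_j$. For i.i.d.\ sub-Gaussian errors, their Theorem~4.3 and Corollary~4.4 show that $q$ is estimated consistently if $\min_j d_j^2\delta_j/\log n\to\infty$. The weighted errors $d_j^2|\wh\theta_j-\theta_j|$ are then of order $\log q$, up to a slowly diverging factor. For regularly varying errors the two logarithms become $n^{2/\beta}$ and $q^{2/\beta}$, with $\beta$ below the tail index. The authors point out that minimax benchmarks beyond the sub-Gaussian case were not available.

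This paper provides such benchmarks for each individual error distribution, with exact constants, and attains them without using that distribution.

\subsection{Main contributions}

\begin{enumerate}[label=(\alph*)]
\item \textbf{Exact detection threshold for every error law.} Theorem~\ref{thm:threshold} gives the critical constant both for fixed and for vanishing jumps. The lower bounds hold when $F$ is known and the upper bounds when it is not.

\item \textbf{Multiscale change points.} One polynomial-time procedure counts correctly under an explicit condition on each pair $(d_j,\delta_j)$, over all scales and without knowledge of the jumps or spacings (Theorem~\ref{thm:main}). The condition is sharp for vanishing jumps under every $F$. It is also sharp for fixed jumps under symmetric, log-concave and log-convex densities.

\item \textbf{Exact localisation constant.} The same procedure has localisation rate $\log q$ for every $F$. For well separated changes its error is essentially $\log q/\{2\cC(d_j)\}$, where $\cC$ is the Chernoff information. This cannot be improved (Proposition~\ref{prop:loc}).

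\item \textbf{Limit of adaptation.} Our guarantees credit a small jump $d$ with information at most $Wd^2$, for an arbitrarily large constant $W$. Proposition~\ref{prop:noadapt} shows that without this cap no procedure works for all $F$.
\end{enumerate}

Section~\ref{sec:problem} contains the minimax results and a discussion of related work. Section~\ref{sec:method} describes the procedure and its guarantees, and Section~\ref{sec:conc} lists what remains open. The main proofs follow in Section~\ref{sec:proofs}, and the remaining ones are in the Appendix.

\subsubsection*{Notations}

We write $Ph=\int h\,dP$ and $a\wedge b=\min(a,b)$. The Kolmogorov distance between two laws is $\|P-Q\|_\infty$ and the total variation of a function is $\TV(h)$, so that $|Ph-Qh|\le\TV(h)\|P-Q\|_\infty$. A \emph{block} $(a,b]$ is the set of integers $a+1,\dots,b$.

\section{Multiscale change point analysis for a general error law}
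\label{sec:problem}

\subsection{Multiscale change point detection problem}

We observe
\begin{equation}
X_t=f_t+\vep_t,\qquad f_t=\sum_{j=1}^q d_j\,\mathbb{I}_{t>\theta_j},\qquad t=1,\dots,n,
\end{equation}
with integers $0=\theta_0<\theta_1<\dots<\theta_q<\theta_{q+1}=n$ and $d_j\neq0$. Put $D_j=\theta_{j+1}-\theta_j$ and $\delta_j=D_{j-1}\wedge D_j$. The signal may vary with $n$.

The errors are i.i.d.\ with a fixed law $F$ on $\R$, and this is our only assumption on them. Since $F$ need not be centred, it absorbs the initial level of the signal. The law of $\vep_1+x$ is denoted by $F_x$.

\subsection{Measures of information}

For laws $P_0,P_1$ with densities $p_0,p_1$ with respect to some measure, let $\rho_s(P_0,P_1)=\int p_0^{1-s}p_1^s$ for $0<s<1$. Their Chernoff information is $\sup_s\{-\log\rho_s\}$ \citep{chernoff}. Set
\[
R_s(x)=-\log\rho_s(F,F_x)\in[0,\infty],\qquad R=R_{1/2}.
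\]
Then $R_s(x)$ is concave in $s$, and $R_s(-x)=R_{1-s}(x)$. Define
\begin{equation}
\cC(d)=\sup_{0<s<1}R_s(d),\qquad
\cB(d)=\inf_{x\in\R}\{R(x)+R(x+d)\},\qquad
\uB(d)=\inf_{|x|\ge|d|}\cB(x).
\end{equation}
The function $\cC$ measures how well the two sides of a jump can be told apart, and $\cB$ measures how well the jump can be told from a constant. Following \citet{huber}, the Fisher information of an arbitrary law is
\[
\cI=\sup_{\psi\in C_c^1(\R)}J(\psi),\qquad J(\psi)=2F\psi'-F\psi^2 .
\]

\begin{defn}
\label{def:kappa}\hfill
\begin{enumerate}[label=(\alph*)]
\item For $d>0$, a \emph{pattern} on $[0,T]$ is a step function whose pieces have length at least $1$ and whose jumps have modulus at least $d$. Let
\[
\kappa(d)=\inf\ \sup_{0<s<1}\int_0^TR_s\{\phi^0(t)-\phi^1(t)\}\,dt,
\]
where the infimum is over all $T$ and all patterns $\phi^0,\phi^1$ on $[0,T]$ with different numbers of jumps.
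\item A \emph{gauge} is a function $w(d)=(d^2\wedge1)\,\bar w(d)$, where $\bar w$ is even, continuous on $\R$ and bounded away from $0$ and $\infty$.
\end{enumerate}
\end{defn}

\begin{prop}
\label{prop:info}\hfill
\begin{enumerate}[label=(\alph*)]
\item We have $\cI\in(0,\infty]$. As $d\to0$, both $R(d)/d^2$ and $\cC(d)/d^2$ tend to $\cI/8$, and $\cB(d)/d^2$ tends to $\cI/16$. For each $\cI_1\in(0,\cI)$ there is $\sigma>0$ such that, for all $d$,
\[
\cC(d)\ge R(d)\ge(\cI_1d^2/8)\wedge\sigma,\qquad \cB(d)\ge(\cI_1d^2/16)\wedge\sigma .
\]
\item If $F$ has a Lebesgue density, then $\min\{\cB(d),W(d^2\wedge1)\}$ and $\min\{\cC(d),W(d^2\wedge1)\}$ are gauges for every $W>0$.
\item We always have $\uB\le\kappa\le2\uB$. Moreover:
\begin{itemize}
\item $\kappa=\uB$ if $F$ is symmetric about some point;
\item $\kappa(d)=\cB(d)=2R(d/2)$ if $F$ has a log-concave density;
\item $\kappa(d)=\cB(d)=R(d)$ if $F$ lives on a half-line $(a,\infty)$ and has a decreasing log-convex density there.
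\end{itemize}
\end{enumerate}
\end{prop}

Table~\ref{tab:ex} lists some examples, obtained from (c) by direct integration.

\begin{table}[htb]
\centering
\caption{Information for counting ($\kappa$) and for localisation ($\cC$), for $d>0$.}
\label{tab:ex}
\begin{tabular}{l|cc}
\hline\hline
Error law & $\kappa(d)=\cB(d)$ & $\cC(d)$\\ \hline
Standard normal & $d^2/16$ & $d^2/8$\\
Laplace, density $e^{-|x|}/2$ & $d/2-2\log(1+d/4)$ & $d/2-\log(1+d/2)$\\
Uniform on $[0,1]$, $d<1$ & $-2\log(1-d/2)$ & $-\log(1-d)$\\
Standard exponential & $d/2$ & $d$\\
Pareto, density $x^{-2}$ on $(1,\infty)$ & $\log\{d/\log(1+d)\}$ & $\log(1+d)$\\ \hline
\end{tabular}
\end{table}

\subsection{Minimax optimality}

For an integer $\delta$, let $\cS_n(d,\delta)$ be the set of signals with $|d_j|\ge d$ and $\delta_j\ge\delta$ for all $j$. An estimator $\wh q$ \emph{counts} this class if $\inf_{f\in\cS_n(d,\delta)}\p(\wh q=q)\to1$. Counting is \emph{impossible} if this infimum tends to $0$ for every estimator, including those that use $F$.

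\begin{thm}[\textbf{Exact detection threshold}]
\label{thm:threshold}
Let $c\in(0,\infty)$.
\begin{enumerate}[label=(\alph*)]
\item Let $d>0$ be fixed and $\delta/\log n\to c$. There is an estimator, depending only on $(n,d,\delta)$, that counts $\cS_n(d,\delta)$ for every $F$ with $c\,\kappa(d)>1$. If $c\,\kappa(d)<1$, counting is impossible.
\item Let $d\to0$, $n/\delta\to\infty$ and $d^2\delta/\log(n/\delta)\to c$. For each $\zeta\in(0,1]$ there is an estimator, depending only on $(n,\delta,\zeta)$, that counts $\cS_n(d,\delta)$ for every $F$ with $c\,\cI>16(1+\zeta)$. If $c\,\cI<16$, counting is impossible, even among signals whose jumps have modulus at most $2d$.
\end{enumerate}
\end{thm}

\begin{prop}[\textbf{Lower bound for localisation}]
\label{prop:loc}
Let $q\to\infty$, and let $d=d_n>0$ satisfy $\cC(d)=O(1)$ and $n\,\cC(d)/(q\log q)\to\infty$. Consider the signals with exactly $q$ change points, $|d_j|=d$ and $\delta_j\ge n/(3q)$. For every $\zeta\in(0,1)$ and all estimators, which may use $F$, $d$ and $q$,
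\[
\inf_f\p\Big\{\max_j\cC(d)\,|\wh\theta_j-\theta_j|\le\frac{1-\zeta}{2}\log q\Big\}\to0 .
\]
\end{prop}

When $\cI=\infty$, the critical constant in Theorem~\ref{thm:threshold}(b) is zero. One might then hope for a procedure that succeeds, for every $F$, whenever $\delta_j\{\cB(d_j)\wedge1\}$ exceeds a multiple of $\log n$. No such procedure exists.

\begin{prop}[\textbf{Limit of adaptation}]
\label{prop:noadapt}
For every sequence of estimators $\wh q$ there are a law $F$ on $[0,1]$ with density at most $2$, sample sizes $n_i\to\infty$ and jumps $d^{(i)}\to0$ such that $\cB(d^{(i)})\ge1/\log n_i$ and
\[
\limsup_{i\to\infty}\{\p_{0,i}(\wh q\ne0)+\p_{1,i}(\wh q\ne1)\}\ge1 .
\]
Here $\p_{0,i}$ refers to $n_i$ observations without a change, and $\p_{1,i}$ to a single jump $d^{(i)}$ at $\lfloor n_i/2\rfloor$.
\end{prop}

\subsection{Comparison with the existing literature}

\begin{table}[htb]
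\centering
\caption{Guarantees for i.i.d.\ errors and small jumps. Terms reflecting the confidence level are omitted, and $\zeta>0$ is arbitrarily small.}
\label{tab:lit}
{\small
\begin{tabular}{l|l|c|c}
\hline\hline
Reference & Errors & Required $d_j^2\delta_j$ & Bound on $d_j^2|\wh\theta_j-\theta_j|$\\ \hline
\citet{ck} & sub-Gaussian & $\gg\log n$ & order $\log q$\\
\citet{ck} & tail index $>\beta$ & $\gg n^{2/\beta}$ & order $q^{2/\beta}$\\
\citet{vflr} & sub-Gaussian & order $\log(n/\delta_j)$ & order $\log q$\\
Corollary~\ref{cor:small} & arbitrary, unknown & $(16/\cI+\zeta)\log(n/\delta_j)$ & $(4/\cI+\zeta)\log q$\,$^\dagger$\\ \hline
\multicolumn{4}{l}{$^\dagger$ If $d_j^2\delta_j\gg\log q$; of order $\log q$ otherwise.}
\end{tabular}}
\end{table}

Table~\ref{tab:lit} summarises the position. Under sub-Gaussianity, \citet{vflr} obtain the optimal rates at all scales, up to numerical factors. For Gaussian errors, the constant $16$ appears in \citet{jw} as the sharp level at which each of many change points is covered by a significant interval. \citet{dw} study the corresponding question under false discovery rate control. The last two papers also offer distribution-free tests, but their optimal constants concern Gaussian noise.

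For unknown distributions, \citet{padilla} give multiple change point guarantees in terms of the Kolmogorov distance, with logarithmic factors and unspecified constants. The closest precedent for exact adaptation is \citet{ritov}, who estimates a single small change efficiently in regular models. \citet{hr} construct distribution-free confidence sets for a single change and show that they have the optimal order when the likelihood ratio is known. \citet{yadav} give lower bounds involving the Chernoff information for a single change between known laws. We are not aware of an earlier exact threshold for counting under a general error law.

Several ingredients below are borrowed. Minimising the number of change points under multiscale constraints is the principle of \citet{frick}. Scale-dependent thresholds go back to \citet{ds}, and we use sparse grids in the manner of \citet{jw}. Our local statistics are e-values \citep{vw}, minimised over a nuisance parameter as in \citet{wrb}. Learning the efficient score follows \citet{stone}, and level sets of a likelihood walk serve as confidence sets in \citet{siegmund}. The random densities behind Proposition~\ref{prop:noadapt} resemble those used by \citet{cv} for location estimation.

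\section{A two-stage procedure}
\label{sec:method}

\subsection{Methodology}

The inputs are a level $\alpha\in(0,1/2]$ and a tolerance $\zeta\in(0,1]$. Put $\gamma=\zeta/10$.

The design rests on a simple observation. If a set has fewer than $q$ points, then two consecutive change points share their nearest point in the set. Their distances to the set therefore add up to at least their distance from each other. Neither change need be significant alone, but the evidence for the two together is as large as that for one full window.

\subsubsection{Local evidence}

A \emph{score} is a compactly supported, continuously differentiable piecewise polynomial with rational knots and coefficients. List all scores, with repetitions, as $\psi_1=0,\psi_2,\dots$, in such a way that $\psi_a$ vanishes outside $[-a,a]$ and $\max\{\|\psi_a'\|_\infty,\TV(\psi_a)\}\le a$. Set
\[
m_0=\lceil\sqrt{\log n}\,\rceil,\qquad N_n=\lceil(\log m_0)/12\rceil,\qquad \eta_N=e^{-3N}/4,
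\]
and let $\wh F$ be the empirical law of $X_1,\dots,X_{m_0}$.

A \emph{probe} is a pair of blocks $I=(a,a+m]$ and $I'=(b,b+m]$ with $m\ge1$ and $b\ge a+m$. Its \emph{span} is the open interval $(a,b+m)$. At level $N$ we use two kinds of pairs $g=(g_1,g_2)$, each with a size $\lambda$ and a weight $p$:
\begin{enumerate}[label=(\Roman*)]
\item $g=(\psi_k,\psi_l)$ for $k,l\le N$, with $\lambda=1$ and $p=2^{-N}/(2N^2)$;
\item $g=(-\lambda\psi_k,\lambda\psi_k)$ for $k\le N$, with $\lambda=i/\sqrt m$, $i\in\Z$, $|i|\le\sqrt m$, and $p=2^{-N-|i|}/(6N)$.
\end{enumerate}
The weights, summed over all levels, total at most one. With $Z_g(P)=Pe^{g_1}\cdot Pe^{g_2}$, the \emph{evidence} of the probe is
\begin{equation}
\label{eq:evidence}
E=\max_{N\le N_n}\ \inf_{\mu\in\eta_N\Z}\ \max_g\ p\,
\frac{\exp\{\sum_{t\in I}g_1(X_t-\mu)+\sum_{t\in I'}g_2(X_t-\mu)\}}{\{Z_g(\wh F)+\lambda^2e^{-N}\}^m}.
\end{equation}
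For pairs of type (II), the first-order terms in $Z_g$ cancel. This is why the crude estimate $\wh F$ is enough even for very long blocks.

\subsubsection{Stage 1: Counting}

Let $K=\lceil16/\gamma\rceil$, and let $u\le n$ be a power of two. A \emph{test at scale $u$} consists of one probe, or of two probes with disjoint spans. All block endpoints must lie in $u\Z\cap[0,n]$ and within $Ku$ of each other. Let $H_u$ be the number of such tests; it is at most $n/u$ times a constant depending on $K$. A test is \emph{significant} if the product of its evidences exceeds
\[
\tau_u=\frac{4H_u\,(n/u)^\gamma}{\alpha\,(1-2^{-\gamma})}.
\]
A significant test \emph{rejects} a set $A\subset\{1,\dots,n-1\}$ if $A$ meets none of its spans and, when there are two spans, has at most two points between them.

Let $\{\wt\theta_1<\dots<\wt\theta_{\wh q}\}$ be a smallest set that is not rejected. One exists, because the full set is never rejected. Put $\wt\theta_0=0$, $\wt\theta_{\wh q+1}=n$ and $\wt D_j=\wt\theta_{j+1}-\wt\theta_j$.

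\subsubsection{Stage 2: Localisation}

If $\wh q\ge1$, put $M=16/\gamma^2$ and define $z>1$ by $M^2\wh q\,(1+z)e^{-z}=\alpha/4$.

\begin{enumerate}[label=\textbf{Step \arabic*:},leftmargin=*]
\item For $0\le j\le\wh q$, let $m$ be the largest power of two not exceeding $\gamma\wt D_j/4$. Let $T_j$ be the dyadic block $((i-1)m,im]$ for which $(i-1)m<(\wt\theta_j+\wt\theta_{j+1})/2\le im$.

\item For $1\le j\le\wh q$, let $\wh P_0$ and $\wh P_1$ be the empirical laws on $T_{j-1}$ and $T_j$, and put
\[
U=\wh P_0e^{sg}+\sqrt{\frac{z}{2|T_{j-1}|}}\,\TV(e^{sg}),\qquad
V=\wh P_1e^{-(1-s)g}+\sqrt{\frac{z}{2|T_j|}}\,\TV(e^{-(1-s)g}).
\]
Minimise $(1-s)U+sV$ over $s\in n^{-2}\Z\cap(0,1)$ and step functions $g$ with values in $n^{-2}\Z\cap[-n,n]$. Write the minimum as $e^{-\wh c_j}$, and set $\wt g=g+\log(V/U)$ at the minimiser.

\item Let $a$ be the right endpoint of $T_{j-1}$ and $a'$ the left endpoint of $T_j$. For integers $a\le b\le a'$ put $S_b=\sum_{t=a+1}^b\wt g(X_t)$, and define
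\[
\Gamma_j=\big\{b:\ \mathrm{diam}\{b':S_{b'}\le S_b\}\le z/\wh c_j\big\}.
\]
Let $\wh\theta_j$ be the projection of $(\min\Gamma_j+\max\Gamma_j)/2$ onto the interval with centre $\wt\theta_j$ and radius $(\wt D_{j-1}\wedge\wt D_j)/\gamma$.
\end{enumerate}
If a required block is undefined, or $\wh c_j\le0$, or $\Gamma_j$ is empty, we set $\wh\theta_j=\wt\theta_j$.

\begin{rem}
The number of arithmetic operations is polynomial in $n$. In \eqref{eq:evidence}, all $\mu$ farther than $N$ from every observation give the same value. Rejection of $A$ is a property of at most four consecutive points of $A\cup\{0,n\}$, so Stage~1 is a dynamic programme. In Step~2 we may take $g$ to jump only at the data points, and the objective is then additive along the sorted data, which gives another dynamic programme.
\end{rem}

\subsection{Consistency and optimality of the procedure}

Let $\xi_n=2\exp(-2m_0\eta_{N_n}^2)$, which tends to zero.

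\begin{thm}
\label{thm:main}
Let $F$ be any law on $\R$, and let $w\le\cB$ and $v\le\cC$ be gauges. There are constants $C$ and $n_0$, depending only on $(F,w,v,\zeta)$, with the following property. If $n\ge n_0$ and
\begin{equation}
\label{eq:cond}
\delta_j\,w(d_j)\ge(1+\zeta)\log\frac{n}{\alpha\delta_j}+C\qquad\text{for all }j,
\end{equation}
then, with probability at least $1-\alpha-\xi_n$:
\begin{enumerate}[label=(\alph*)]
\item $\wh q=q$;
\item $(d_j^2\wedge1)\,|\wh\theta_j-\theta_j|\le C\log(q/\alpha)$ for all $j$;
\item $v(d_j)\,|\wh\theta_j-\theta_j|\le\frac{1+\zeta}{2}\log(q/\alpha)+C$ for all $j$ with $\delta_jv(d_j)\ge C\log(q/\alpha)$.
\end{enumerate}
\end{thm}

The procedure uses neither $F$ nor the gauges. Suitable gauges exist for every $F$ by Proposition~\ref{prop:info}(a). If $F$ has a density, we may take $\cB$ and $\cC$ themselves, capped as in Proposition~\ref{prop:info}(b). Condition \eqref{eq:cond} then reaches the threshold of Theorem~\ref{thm:threshold}(a) whenever $\kappa=\uB$, and it is within a factor of two otherwise. Part (c) matches Proposition~\ref{prop:loc} wherever the cap is inactive.

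\citet{ck} assume bounded jumps and at least $\min_jd_j^2\delta_j/\log n\to\infty$. For $\alpha\ge1/n$ and large $n$, this implies \eqref{eq:cond} and the condition in (c) for every $j$. Hence their sub-Gaussian rates hold for every error law.

\begin{cor}
\label{cor:small}
Let $F$ be any law and $0<\cI_0<\cI/(1+\zeta)$. Suppose that $\max_j|d_j|\to0$ and $\alpha\to0$. If
\[
d_j^2\delta_j\ge\frac{16}{\cI_0}\log\frac{n}{\alpha\delta_j}\qquad\text{for all }j,
\]
then $\p(\wh q=q)\to1$. If also $\min_jd_j^2\delta_j/\log(q/\alpha)\to\infty$, then
\[
\p\Big\{\wh q=q;\ \max_jd_j^2|\wh\theta_j-\theta_j|\le\frac{4}{\cI_0}\log\frac q\alpha\Big\}\to1 .
\]
\end{cor}

\begin{proof}
Choose $\cI_1\in((1+\zeta)\cI_0,\cI)$, and use the lower bounds in Proposition~\ref{prop:info}(a) as gauges. The additive constants are absorbed because $\log(1/\alpha)\to\infty$.
\end{proof}

\begin{rem}[Serial dependence]
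\label{rem:dep}
Suppose that the errors have common law $F$ and are absolutely regular with coefficients $\beta(\cdot)$. By the definition of these coefficients and induction, the law of $(\vep_\ell,\vep_{2\ell},\dots)$ up to time $n$ is within $n\beta(\ell)/\ell$ of a product law in total variation. The series $X_\ell,X_{2\ell},\dots$ has change points $\lfloor\theta_j/\ell\rfloor$.

Apply the procedure to this series and multiply the estimated locations by $\ell$. For $n/\ell$ large and a larger $C$, Theorem~\ref{thm:main} holds with $w$, $v$ and $d_j^2\wedge1$ divided by $\ell$, with probability at least $1-\alpha-\xi_{\lfloor n/\ell\rfloor}-n\beta(\ell)/\ell$. The factor $\ell$ cannot be improved over all $(\ell-1)$-dependent errors, since repeating each term of an i.i.d.\ sequence $\ell$ times reproduces the independent model with $n/\ell$ observations.
\end{rem}

\section{Conclusions and outlook}
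\label{sec:conc}

For independent errors, the threshold for counting change points is a functional of the error law, and it can be reached without knowing that law. The same is true of the localisation constant for well separated changes.

The results have four limitations. First, the constants $C$ and $n_0$ depend on $F$ and are very large, and the cost is well above the $O(n\log n)$ of \citet{ck}. The procedure shows what is attainable and is not meant for use as it stands. Second, when $\kappa>\uB$, the exact threshold is attained only by the estimator of Section~\ref{sec:pf:upper}, for which we claim no polynomial running time. Third, when $\cI=\infty$ and $d\to0$, we show that the critical spacing is $o\{d^{-2}\log(n/\delta)\}$ but do not determine its order. Fourth, dependence is treated only by thinning, and we do not obtain exact constants for a given dependent process.

\section{Main proofs}
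\label{sec:proofs}

Constants may depend on $(F,w,v,\zeta)$, but not on $n$, $\alpha$ or the signal. We use the Dvoretzky--Kiefer--Wolfowitz (DKW) inequality: the empirical law $\wh P$ of $m$ independent draws from $P$ satisfies $\p(\|\wh P-P\|_\infty>y)\le2e^{-2my^2}$ \citep{massart}.

\subsection{Auxiliary lemmas}

\begin{lem}
\label{lem:scores}\hfill
\begin{enumerate}[label=(\alph*)]
\item For laws $P_0,P_1$ on $\R$, $s\in(0,1)$ and bounded measurable $g$,
\[
\rho_s(P_0,P_1)\le(P_0e^{sg})^{1-s}(P_1e^{-(1-s)g})^s\le(1-s)P_0e^{sg}+sP_1e^{-(1-s)g}.
\]
For each $b>0$, the infimum of the right-hand side over $g\in\{b\psi_1,b\psi_2,\dots\}$ is $\rho_s(P_0,P_1)$.
\item We have $\cI=\sup_aJ(\psi_a)$. For each score $\psi$, as $d\to0$,
\[
\tfrac12Fe^{d\psi/2}+\tfrac12F_de^{-d\psi/2}=1-J(\psi)d^2/8+o(d^2).
\]
\item For each $W>0$ there are a score $\psi_*$, a number $x_1$ and a bounded measurable function $h$ such that $Fe^{\psi_*}\cdot Fh<e^{-2W}$, and $e^{-\psi_*(y+x)}\le h(y)$ for all $y\in\R$ and $|x|>x_1$.
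\end{enumerate}
\end{lem}

\begin{proof}
(a) The two inequalities are those of H\"older and of the arithmetic and geometric means. Let $g$ be $\log(p_1/p_0)$ truncated at $\pm T$. The integrand on the right is then at most $p_0+p_1$, and it tends to $p_0^{1-s}p_1^s$ as $T\to\infty$. Every bounded measurable function is a $(P_0+P_1)$-a.e.\ limit of a uniformly bounded sequence from $\{b\psi_a\}$. Dominated convergence gives the claim.

(b) Scores are dense in $C_c^1(\R)$ for the norm $\|\psi\|_\infty+\|\psi'\|_\infty$. The expansion follows from Taylor's formula and $F_d\psi-F\psi=dF\psi'+o(d)$.

(c) Take $\psi_*\le0$ so negative on so long an interval that $Fe^{\psi_*}<e^{-2W}/2$. If its support lies in $[-a,a]$, put $h(y)=\exp(\|\psi_*\|_\infty\mathbb{I}_{|y|\ge x_1-a})$, and choose $x_1$ so that $Fh\le2$.
\end{proof}

Let $\Omega_0=\{\|\wh F-F\|_\infty\le\eta_{N_n}\}$. If $\theta_1\ge m_0$, then $\p(\Omega_0)\ge1-\xi_n$.

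For a pair $g$ of level $N$ we have $Z_g(P)=\iint k\,dP\,dP$. Here $k(x,y)=e^{g_1(x)+g_2(y)}$ for type (I), and $k(x,y)=\cosh[\lambda\{\psi(x)-\psi(y)\}]$ for type (II) with score $\psi$. In either variable, $k$ has Lipschitz constant and total variation at most $\lambda^2Ne^N$. Since $2Ne^N\eta_N\le e^{-N}/2$, it follows that on $\Omega_0$,
\begin{equation}
\label{eq:sandwich}
Z_g(F_x)\le Z_g(\wh F)+\lambda^2e^{-N}\le Z_g(F)+2\lambda^2e^{-N}\qquad\text{for }N\le N_n,\ |x|\le\eta_N .
\end{equation}

\begin{lem}
\label{lem:evidence}
Consider a probe with blocks of length $m$. Suppose that the signal equals a constant $\mu_0$ on $I$ and $\mu_0+d$ on $I'$.
\begin{enumerate}[label=(\alph*)]
\item If $d=0$, then $E\le E^+$ on $\Omega_0$, where $\E E^+\le1$.
\item If $d\ne0$ and $n$ is large, then $1/E\le E^-$ on $\Omega_0$, where $\E E^-\le C_1e^{-2(1-\gamma)mw(d)}$ for a constant $C_1\ge1$.
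\end{enumerate}
The variables $E^\pm$ are nonnegative and depend only on the errors in $I\cup I'$.
\end{lem}

\begin{proof}
(a) At level $N$, take the grid point $\mu$ nearest to $\mu_0$. By \eqref{eq:sandwich}, the denominator in \eqref{eq:evidence} is at least $Z_g(F_{\mu_0-\mu})^m$, which is the mean of the numerator. Now replace both maxima by sums.

(b) We use a single level $N$, chosen large below but independent of $n$, $m$ and $d$. For $\mu\in\eta_N\Z$, put $x=\mu_0-\mu$ and $y=x+d$. By \eqref{eq:sandwich}, the reciprocal of the term of \eqref{eq:evidence} belonging to $(\mu,g)$ is bounded on $\Omega_0$ by a function of the errors in $I\cup I'$ with mean $p^{-1}\Phi_g(x,y)^m$, where
\[
\Phi_g(x,y)=\{Z_g(F)+2\lambda^2e^{-N}\}\,F_xe^{-g_1}\,F_ye^{-g_2}.
\]
We choose $g$ according to the size of $(x,y)$.

\emph{Case 1: $\max(|x|,|y|)\le x_0$.} Let $w_0=\lim_{d\to0}w(d)/d^2$. Then $w_0\le\cI/16$ by Proposition~\ref{prop:info}(a), so some score $\psi$ has $J(\psi)>16(1-\gamma)w_0$. Use type (II) with this score, and let $i$ be $d\sqrt m/4$ rounded towards zero.

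Uniformly over laws $P$, we have $\log Pe^{\lambda\psi}\le\lambda P\psi+\lambda^2P\psi^2/2+O(|\lambda|^3)$. Also $Z_g(F)\ge1$, $|\lambda|\le|d|/4$ and $F_y\psi-F_x\psi=\int_x^yF_t\psi'\,dt$. Hence
\[
\log\Phi_g(x,y)\le2\lambda^2F\psi^2-\lambda d\,F\psi'+\sigma d^2,
\]
where $\sigma$ is as small as we wish once $x_0$ is small and $N$ is large. Since $|\lambda-d/4|\le m^{-1/2}$,
\[
\log\{p^{-1}\Phi_g(x,y)^m\}\le-md^2\{J(\psi)/8-\sigma\}+O(1+|d|\sqrt m).
\]
The inequality $J(\psi)/8>2(1-\gamma)w_0$ is strict. So for $x_0$ small and $N$ large, the right-hand side is at most $-2(1-\gamma)mw(d)+O(1)$. Fix such an $x_0$.

\emph{Case 2: $\max(|x|,|y|)>x_1$.} Take $\psi_*$, $x_1$ and $h$ from Lemma~\ref{lem:scores}(c) with $W=\sup w$. If $|x|>x_1$, use $g=(\psi_*,0)$. For all such $\mu$ at once, the reciprocal of the term is at most
\[
p^{-1}(Fe^{\psi_*}+2e^{-N})^m\prod_{t\in I}h(\vep_t).
\]
For $N$ large, this has mean at most $p^{-1}e^{-2Wm}$. If $|y|>x_1$, use $(0,\psi_*)$ in the same way.

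\emph{Case 3: $x_0\le\max(|x|,|y|)\le x_1$.} At each point of this compact set, $R(x)+R(y)$ is positive and at least $\cB(y-x)\ge w(y-x)$. It therefore exceeds $(1-\gamma)w(y-x)$. By Lemma~\ref{lem:scores}(a), $\inf_aFe^{\psi_a}F_xe^{-\psi_a}=e^{-2R(x)}$. So there are a pair of type (I) and a level $N$ with
\[
\Phi_g(x,y)<e^{-2(1-\gamma)w(y-x)} .
\]
This inequality persists in a neighbourhood of $(x,y)$ and for all larger $N$. By compactness, one level serves for the whole set.

Fix $N$ large enough for all three cases; then $N\le N_n$ for large $n$. At most $2\max(x_0,x_1)/\eta_N+1$ grid points fall under Cases 1 and 3. Let $E^-$ be the sum of their bounds and of the two bounds from Case~2.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Since $w$ is bounded, \eqref{eq:cond} gives $\min_jD_j\ge m_0$ for large $n$. Thus $\p(\Omega_0)\ge1-\xi_n$. We exclude four further events, each of probability at most $\alpha/4$.

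\paragraph{The true set is not rejected.}
Consider a test whose spans contain no change point. By Lemma~\ref{lem:evidence}(a), independence and Markov's inequality, the probability that it is significant and $\Omega_0$ occurs is at most $1/\tau_u$. We have $\sum_uH_u/\tau_u\le\alpha/4$. Outside this first event, $\wh q\le q$. This settles the case $q=0$, so let $q\ge1$.

\paragraph{Certain tests are significant.}
Given a length $D\ge m_0$, let $u$ be the largest power of two with $u\le\gamma D/4$. For $0\le r\le\delta_j$, put $a=u\lfloor\theta_j/u\rfloor$ and $m=u(\lfloor r/u\rfloor-1)\ge r-2u$. Let $\Pi_j(r)$ be the probe with blocks $(a-m,a]$ and $(a+u,a+u+m]$; it is omitted if $m\le0$. Its span contains $\theta_j$ and lies in $(\theta_j-r,\theta_j+r)$, and Lemma~\ref{lem:evidence}(b) applies to it with $d=d_j$.

We call the following tests \emph{key}:
\begin{itemize}
\item $\Pi_j(r)$, for $D=\delta_j$ and $r=(1-\gamma)D$;
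\item $\{\Pi_j(r),\Pi_{j+1}(r')\}$, for $1\le j<q$, $D=D_j$, $r\le\delta_j$, $r'\le\delta_{j+1}$ and $r+r'=(1-\gamma)D$.
\end{itemize}
They are tests at scale $u$, because their spans are disjoint and lie in a stretch of length $2D\le Ku$. For each $j$ there are at most $(K+1)^2+1$ distinct key tests.

In a key test, the values of $m$ add up to at least $(1-\gamma)D-4u\ge(1-2\gamma)D$. Every change point $\theta_i$ involved has $\delta_i\le D$, so \eqref{eq:cond} gives
\[
Dw(d_i)\ge(1+10\gamma)\log\{n/(\alpha D)\}+C .
\]
For $\gamma\le1/10$ we have $2(1-\gamma)(1-2\gamma)\ge1$ and $2(1-\gamma)(1-2\gamma)(1+10\gamma)\ge2+\gamma$. By Lemma~\ref{lem:evidence}(b) and independence, the probability that $\Omega_0$ occurs and the test is not significant is at most
\[
\tau_u\,C_1^2\,e^{-C}(\alpha D/n)^{2+\gamma}\le C_2\,e^{-C}\alpha D/n .
\]
Now $\sum_j\delta_j+\sum_jD_j\le2n$. So for $C$ large, all key tests are significant outside a second event of probability $\alpha/4$.

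\paragraph{Proof of (a).}
Let $A$ be a set that is not rejected, and let $\Delta_j$ be the distance from $\theta_j$ to $A$. The key tests of the first kind give $\Delta_j<(1-\gamma)\delta_j$. Next, if $[\theta_j,\theta_{j+1}]$ contains at most two points of $A$, then
\begin{equation}
\label{eq:pair}
\Delta_j+\Delta_{j+1}<(1-\gamma)D_j .
\end{equation}
Otherwise we could choose $r\le\Delta_j$ and $r'\le\Delta_{j+1}$ with sum $(1-\gamma)D_j$, and the corresponding key test would reject $A$.

Assign to each $\theta_j$ a nearest point of $A$. This assignment is nondecreasing. If $\theta_j$ and $\theta_{j+1}$ received the same point, then $\Delta_j+\Delta_{j+1}\ge D_j$, so $[\theta_j,\theta_{j+1}]$ would contain at most one point of $A$. This contradicts \eqref{eq:pair}. Hence $|A|\ge q$, which proves (a).

For the selected set, it follows that $\Delta_j=|\wt\theta_j-\theta_j|$ and $\wt\theta_j\in(\theta_{j-1},\theta_{j+1})$. Only $\wt\theta_j$ and $\wt\theta_{j+1}$ can then lie in $[\theta_j,\theta_{j+1}]$. So \eqref{eq:pair} holds for all $0\le j\le q$, with $\Delta_0=\Delta_{q+1}=0$.

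\paragraph{The training blocks.}
By \eqref{eq:pair}, $\gamma D_j\le\wt D_j\le2D_j$. Moreover, the midpoint of $[\wt\theta_j,\wt\theta_{j+1}]$ lies in $[\theta_j,\theta_{j+1}]$, at distance at least $\gamma D_j/2$ from both ends. Therefore $T_j$ belongs to the deterministic family $\mathcal T_j$ of dyadic blocks in $(\theta_j,\theta_{j+1}]$ of length at least $\gamma^2D_j/8$. This family has at most $M$ members.

From now on, $z$ is computed with the true $q$. By the DKW inequality, the empirical law of every $T\in\bigcup_j\mathcal T_j$ is within $\sqrt{z/(2|T|)}$ of its true law, outside a third event of probability $2M(q+1)e^{-z}\le\alpha/4$.

\paragraph{The sets $\Gamma_j$ cover.}
Fix $j$ and a pair of blocks in $\mathcal T_{j-1}\times\mathcal T_j$, and run Steps 2 and 3 with them. Let $P_0$ and $P_1$ be the laws of the observations before and after $\theta_j$. Condition on the observations in the two blocks, and suppose that they satisfy the DKW bound and that $\wh c_j>0$. Then $P_0e^{sg}\le U$ and $P_1e^{-(1-s)g}\le V$, so
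\[
\max\{P_0e^{s\wt g},P_1e^{-(1-s)\wt g}\}\le U^{1-s}V^s\le e^{-\wh c_j}.
\]
The observations between the blocks are independent of those in them. Consequently
\[
\exp\{s(S_{\theta_j}-S_{\theta_j-l})+\wh c_jl\}\qquad\text{and}\qquad\exp\{(1-s)(S_{\theta_j}-S_{\theta_j+l})+\wh c_jl\}
\]
are independent nonnegative supermartingales in $l\ge0$, each starting at one.

Let $L_\pm$ be the largest $l$ with $S_{\theta_j\pm l}\le S_{\theta_j}$. The maximal inequality for supermartingales gives $\p(\wh c_jL_\pm\ge y)\le e^{-y}$. Comparing with two independent exponential variables, we obtain
\[
\p(\theta_j\notin\Gamma_j)=\p\{\wh c_j(L_-+L_+)>z\}\le(1+z)e^{-z}.
\]
Sum over $j$ and over the at most $M^2$ pairs. Outside a fourth event of probability $\alpha/4$, we have $\theta_j\in\Gamma_j$ whenever $\wh c_j>0$.

If $b$ maximises $S$ over $\Gamma_j$, then $\Gamma_j\subset\{b':S_{b'}\le S_b\}$, so $\Gamma_j$ has diameter at most $z/\wh c_j$. The interval onto which we project contains $\theta_j$, and its radius is at most $2\delta_j/\gamma$. Therefore
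\begin{equation}
\label{eq:err}
|\wh\theta_j-\theta_j|\le4\delta_j/\gamma,\qquad\text{and}\qquad|\wh\theta_j-\theta_j|\le z/(2\wh c_j)\ \text{ if }\wh c_j>0 .
\end{equation}

\paragraph{Proof of (b) and (c).}
We claim that for each $d\ne0$ there are $s\in(0,1)$ and a function $g$, with $O(1)$ monotone pieces and $\|g\|_\infty=O(\sqrt{v(d)})$, such that
\begin{equation}
\label{eq:witness}
(1-s)Fe^{sg}+sF_de^{-(1-s)g}<e^{-(1-\gamma)v(d)} .
\end{equation}
For small $|d|$, take $s=1/2$ and $g=d\psi$ in Lemma~\ref{lem:scores}(b). A suitable $\psi$ exists because $\lim_{d\to0}v(d)/d^2\le\cI/8$. For $|d|>x_1$, use Lemma~\ref{lem:scores}(c) with $W=\sup v$, and take $s=1/2$ and $g=2\psi_*+\log(Fh/Fe^{\psi_*})$. In the remaining compact range, Lemma~\ref{lem:scores}(a) and $v\le\cC$ provide $s$ and a score for each $d$. These also work for nearby $d$, so finitely many suffice. This proves the claim.

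Take $d=d_j$, and translate $g$ by the level of the signal before $\theta_j$. Round $s$ to its grid and round the values of $g$ towards zero. This changes the left-hand side of \eqref{eq:witness} by $O(n^{-2})$, and the total variations in $U$ and $V$ are $O(\sqrt{v(d_j)})$. Both training blocks have length at least $\gamma^2\delta_j/8$, so
\[
e^{-\wh c_j}\le e^{-(1-\gamma)v(d_j)}+O\big(\sqrt{v(d_j)z/\delta_j}+n^{-2}\big).
\]
Since $v$ is bounded, there is $C_3$ such that $\delta_jv(d_j)\ge C_3z$ implies $\wh c_j\ge(1-2\gamma)v(d_j)$.

Finally, $z\le(1+\gamma)\log(q/\alpha)+O(1)$ and $(1+\gamma)/(1-2\gamma)\le1+\zeta$. The second bound in \eqref{eq:err} now gives (c), and it gives (b) when $\delta_jv(d_j)\ge C_3z$. For the other $j$, (b) follows from the first bound in \eqref{eq:err}. \qed

\subsection{Proof of the upper bounds in Theorem~\ref{thm:threshold}}
\label{sec:pf:upper}

For (b), choose $\cI_1<\cI$ with $c\,\cI_1>16(1+\zeta)$. Apply Theorem~\ref{thm:main} with $\alpha=1/\log(n/\delta)$ and $w(x)=v(x)=(\cI_1x^2/16)\wedge\sigma$. For large $n$, condition \eqref{eq:cond} holds throughout $\cS_n(d,\delta)$. We turn to (a).

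\paragraph{The estimator.}
A \emph{check} consists of at most $N_n$ disjoint blocks $I_i$ inside a stretch of length $\log^2n$, together with scores $g_i\in\{\psi_1,\dots,\psi_{N_n}\}$. There are $H=n^{1+o(1)}$ checks. A check rejects a signal $f^*$ if
\[
\sum_i\sum_{t\in I_i}\big\{g_i(X_t-f_t^*)-\log(\wh Fe^{g_i}+e^{-N_n})\big\}>\log(H\log n).
\]
Let $\wh q$ be the smallest number of change points of a signal in $\cS_n(d,\delta)$ that no check rejects, or zero if there is no such signal.

By \eqref{eq:sandwich} and Markov's inequality, the true signal $f$ is rejected with probability at most $\xi_n+1/\log n$. It remains to show that every $f^*\in\cS_n(d,\delta)$ with a different number of change points is rejected. Choose a finite $\kappa'$ and $\epsilon\in(0,1/4)$ with $1/c<\kappa'<(1-2\epsilon)\kappa(d)$.

\paragraph{Reduction to a short fragment.}
Call a change point of $f$ and a change point of $f^*$ \emph{partners} if they are at most $\epsilon\delta$ apart. Each change point has at most one partner. Delete the observations between partners and cut the series there. Next, consider each piece of the common refinement of the two segmentations that is longer than $2\delta$. Keep $\delta$ observations at each of its ends, delete the rest and cut there.

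The cuts remove equally many change points of $f$ and of $f^*$. So on some fragment the two signals have different numbers of jumps. On this fragment:
\begin{itemize}
\item the pieces of each signal have length at least $(1-2\epsilon)\delta$;
\item the pieces $I_1,\dots,I_k$ of the common refinement have lengths $\ell_i\delta$ with $\ell_i\in[\epsilon,2]$;
\item each interior boundary is a jump of exactly one signal, so the values $y_i$ of $f-f^*$ on $I_i$ satisfy $|y_{i+1}-y_i|\ge d$.
\end{itemize}
Take $\psi_*$, $x_1$ and $h$ from Lemma~\ref{lem:scores}(c) with $W=\kappa'/\epsilon$. Choose $k_0$ with $\lfloor k_0/2\rfloor\,\epsilon\inf_{|x|\ge d/2}R(x)>\kappa'$.

Suppose first that all $|y_i|\le x_1$, and retain only the first $k\wedge k_0$ pieces. Then
\begin{equation}
\label{eq:cost}
\sup_s\sum_i\ell_iR_s(y_i)>\kappa' .
\end{equation}
For $k\le k_0$ this follows from Definition~\ref{def:kappa}, after dilating time by $(1-2\epsilon)^{-1}$. For $k>k_0$ it holds because one of any two consecutive $|y_i|$ is at least $d/2$. The conditions on $(\ell_i,y_i)_i$ used in either argument are closed and bounded, and there are finitely many ways to assign the boundaries to the two signals. So these vectors lie in a fixed compact set on which \eqref{eq:cost} holds everywhere.

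At each point of this set, Lemma~\ref{lem:scores}(a) provides $s$, scores $g_i$ and $\eta>0$ such that
\begin{equation}
\label{eq:cert}
\sum_i\ell_i\{(1-s)\log Fe^{g_i}+s\log Fh_i\}<-\kappa',
\end{equation}
where $h_i(x)=\sup_{|y-y_i|\le\eta}\exp\{-(1-s)g_i(x+y)/s\}$. The inequality persists for nearby $\ell_i$. By compactness, a finite list of tuples $(s,(g_i,h_i)_i)$ suffices. If instead some $|y_i|>x_1$, we retain that piece alone and add the tuple $(1/2,\psi_*,h)$ to the list.

To summarise, there is a finite list, independent of $n$, $f$ and $f^*$, with the following property. For each $f^*$ with the wrong number of change points, some tuple from the list and some blocks $I_i$ satisfy \eqref{eq:cert} and
\[
\exp\{-(1-s)g_i(X_t-f_t^*)/s\}\le h_i(\vep_t)\qquad\text{for }t\in I_i .
\]
For large $n$, these blocks and scores form a check.

\paragraph{The union bound.}
Suppose that $\Omega_0$ occurs and this check does not reject $f^*$. By \eqref{eq:sandwich} and $\sum_i|I_i|=O(\log n)$,
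\[
\sum_i\sum_{t\in I_i}\log h_i(\vep_t)\ge-\frac{1-s}{s}\Big\{\sum_i|I_i|\log Fe^{g_i}+(1+o(1))\log n\Big\}.
\]
This event depends on $f^*$ only through the blocks and the tuple. By Markov's inequality and \eqref{eq:cert}, its probability is at most
\[
\exp\big[\{(1-s+o(1))\log n-\kappa'\delta\}/s\big]\le n^{-c\kappa'+o(1)} .
\]
There are $n^{1+o(1)}$ choices of blocks and tuple, and $c\kappa'>1$. All bounds are uniform in $f$. \qed

\subsection{Proof of the lower bounds in Theorem~\ref{thm:threshold} and of Proposition~\ref{prop:loc}}

We need a version of Chernoff's lower bound that is uniform over pairs of laws.

\begin{lem}
\label{lem:chernoff}
Let $P_0,P_1$ have Chernoff information $\chi\le W$, and let $\beta_r=\int dP_0^{\otimes r}\wedge dP_1^{\otimes r}$. For every $\eta\in(0,1/2)$,
\[
-\log\beta_r\le\frac{r\chi}{1-\eta}+\frac{\sqrt{2e^Wr\chi}}{\eta}.
\]
In particular, $Q\beta_r\to\infty$ whenever $Q\to\infty$, $\chi=O(1)$ and $\limsup r\chi/\log Q<1$.
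\end{lem}

\begin{proof}
The function $\Lambda(s)=\log\rho_s(P_0,P_1)$ is convex and takes values in $[-\chi,0]$. Let $s$ minimise it over $[\eta,1-\eta]$. By symmetry we may assume $\Lambda'(s)\ge0$. Then either $\Lambda'(s)=0$ or $s=\eta$, and convexity gives $s\Lambda'(s)\le\eta\chi/(1-\eta)$.

For $y\ge0$ we have $y\le(y+2)(1-e^{-y/2})$ and $(y+2)e^{-\eta y/2}\le2/\eta$. Taking $y=|\log(p_1/p_0)|$ yields
\[
p_0^{1-s}p_1^s\log^2(p_1/p_0)\le4\eta^{-2}(\sqrt{p_0}-\sqrt{p_1})^2 .
\]
Since $\int(\sqrt{p_0}-\sqrt{p_1})^2\le2\chi$, it follows that $\Lambda''(s)\le8e^W\chi/\eta^2$.

Let $Y$ be the sum of $\log(p_1/p_0)$ over $r$ independent draws from the density proportional to $p_0^{1-s}p_1^s$, and let $Y_-=\max(-Y,0)$. Then
\[
\beta_r=e^{r\Lambda(s)}\E e^{-sY-Y_-},\qquad \E Y=r\Lambda'(s)\ge0,\qquad \E Y_-\le\tfrac12\sqrt{r\Lambda''(s)} .
\]
Jensen's inequality completes the proof.
\end{proof}

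\paragraph{Counting.}
We use two vectors $\phi^0,\phi^1$ of equal length with different numbers of jumps, and an integer $r$. Let $\chi$ be the Chernoff information between the laws of the two vectors after adding i.i.d.\ errors.

For (a), take two patterns for which the supremum in Definition~\ref{def:kappa} is below $1/c$. Round the lengths of the pieces of their common refinement up to multiples of $1/k$. For $k$ large, the supremum stays below $1/c$. Sample each pattern $k$ times per unit length, and let $r=\lceil\delta/k\rceil$.

For (b), take $\phi^0=(0,d)$, $\phi^1=(d/2,d/2)$ and $r=\delta$. Then $\chi=2R(d/2)\sim\cI d^2/16$. In both cases $\chi=O(1)$ and $\limsup r\chi/\log(n/\delta)<1$.

Add a common constant to both vectors so that their smallest entry is $d$. For $\omega\in\{0,1\}^Q$, build a signal from $Q\asymp n/\delta$ cells followed by at least $\delta$ zeros. Cell $i$ consists of $\delta$ zeros and then $\phi^{\omega_i}$, with each entry repeated $r$ times. These signals belong to $\cS_n(d,\delta)$, and in (b) their jumps have modulus at most $2d$. The number of change points is a nonconstant affine function of $\sum_i\omega_i$.

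Under the uniform prior on $\omega$, the posterior is a product of Bernoulli laws with i.i.d.\ parameters $\pi_i$. We have $\E\pi_i(1-\pi_i)\ge\beta_r/4$. By Lemma~\ref{lem:chernoff} and Chebyshev's inequality, the posterior variance $\sum_i\pi_i(1-\pi_i)$ of $\sum_i\omega_i$ tends to infinity in probability. By the Berry--Esseen theorem, the largest posterior atom of $\sum_i\omega_i$ tends to zero in probability. So the average success probability of any estimator tends to zero. \qed

\paragraph{Localisation.}
Let $r=\lfloor(1-\zeta)\log q/\cC(d)\rfloor+1$, which is $o(n/q)$. Let the signal alternate between $0$ and $d$, with $\theta_j=j\lfloor n/(q+1)\rfloor+r\omega_j$ and $\omega$ uniform on $\{0,1\}^q$. On the event in Proposition~\ref{prop:loc}, all errors are below $r/2$, so $\omega$ is recovered exactly. This requires solving $q$ independent testing problems between $F^{\otimes r}$ and $F_d^{\otimes r}$. The probability of doing so is at most $(1-\beta_r/2)^q$, which tends to zero by Lemma~\ref{lem:chernoff}. \qed

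\appendix
\section{Proofs of the remaining results in Section~\ref{sec:problem}}

\subsection{Proof of Proposition~\ref{prop:info}}

The function $s\mapsto1-\rho_s$ is concave and nonnegative. Hence, for even $k\ge4$,
\begin{equation}
\label{eq:grid}
\max_{1\le i<k}(1-\rho_{i/k})\ge(1-2/k)\sup_s(1-\rho_s).
\end{equation}

(a) Take $\psi\in C_c^1(\R)$ with $\psi'\ge-1$ everywhere and $\psi'=1$ on an interval of probability above $1/2$. Then $F\psi'>0$, so a small positive multiple of $\psi$ shows that $\cI>0$. Lemma~\ref{lem:scores}(a) and (b) give $\liminf_{d\to0}R(d)/d^2\ge\cI/8$.

Now let $\cI<\infty$. Then $F$ has an absolutely continuous density $p$ with $\int p'^2/p=\cI$ \citep[Theorem~4.2]{huber}. For such a density, with $p_d=p(\cdot-d)$, the quotient $(\sqrt{p_d}-\sqrt p)/d$ converges in $L^2$ to $-p'\mathbb{I}_{p>0}/(2\sqrt p)$ \citep[Section~12.2]{lr}. Write
\[
1-\rho_s(F,F_d)=\int(\sqrt{p_d}-\sqrt p)^2\,k_s(p_d/p),\qquad k_s(y)=\frac{1-s+sy-y^s}{(\sqrt y-1)^2}.
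\]
The function $k_s$ extends continuously to $[0,\infty]$, with $k_s(1)=2s(1-s)$. So $\{1-\rho_s(F,F_d)\}/d^2\to s(1-s)\cI/2\le\cI/8$. By \eqref{eq:grid}, $\limsup_{d\to0}\cC(d)/d^2\le\cI/8$. This proves the limits for $R$ and $\cC$.

For $|x|\ge x_0>0$, the comparison of Hellinger and total variation distances gives
\[
R(x)\ge\tfrac12\|F-F_x\|_\infty^2\ge\tfrac12\sup_yF\big((y-x_0,y]\big)^2>0 .
\]
Together with the limit at zero, this yields the lower bound for $R$. The lower bound for $\cB$ follows from $x^2+(x+d)^2\ge d^2/2$. The limit for $\cB$ then follows from $\cB(d)\le2R(d/2)$.

(b) By H\"older's inequality and the continuity of translation in Lebesgue spaces, each $\rho_s(F,F_d)$ is uniformly continuous in $d$. Hence $R\wedge W$ is uniformly continuous, and so is $\cB\wedge W$. By \eqref{eq:grid}, $1-e^{-\cC}$ is a uniform limit of continuous functions. The remaining properties of a gauge follow from (a).

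(c) Suppose that $\phi^0$ has more jumps than $\phi^1$. If $\phi^1$ is constant within distance $r\le1$ of a jump of $\phi^0$, then this neighbourhood contributes at least $r\uB(d)$ to $\int R(\phi^0-\phi^1)$. If $r=1$ is possible for some jump, the integral is at least $\uB(d)$. Otherwise, two consecutive jumps of $\phi^0$ share a nearest jump of $\phi^1$. This gives two disjoint neighbourhoods of the above kind whose radii add up to $1$. Thus $\kappa\ge\uB$.

For the upper bounds, compare the pattern with levels $0$ and $d'\ge d$ on two unit pieces with the constant $x$. The integral is $R_s(-x)+R_s(d'-x)$. It is concave and nonnegative in $s$, so its supremum is at most twice its value at $s=1/2$. This gives $\kappa\le2\uB$. If $F$ is symmetric, or if $x=d'/2$, the integral is invariant under $s\mapsto1-s$, and the supremum is attained at $s=1/2$. So $\kappa=\uB$ for symmetric $F$, and $\kappa(d)\le2R(d/2)$ for every $F$.

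Next, compare the levels $0,d,2d$ on three unit pieces with a single jump from $0$ to $2d$ at $3/2$. The integral is $\{R_s(d)+R_{1-s}(d)\}/2\le R(d)$. So $\kappa(d)\le R(d)$ for every $F$.

Finally, $e^{-R(x)}=\int\sqrt{p(y)p(y+x)}\,dy$. If $p$ is log-concave, this is a convolution of log-concave functions and hence log-concave. Then $R$ is even and convex, and $\uB(d)=\cB(d)=2R(d/2)$. If $p$ is decreasing and log-convex on a half-line, then for $x\ge0$ the integral is a mixture of decreasing log-convex functions of $x$. Then $R$ is increasing and concave on $[0,\infty)$, hence subadditive on $\R$, and $\uB=\cB=R$. \qed

\subsection{Proof of Proposition~\ref{prop:noadapt}}

Let $n_i=\lceil\exp(2^{i+2})\rceil$ and $d^{(0)}=1$. Let $d^{(i)}$ be a power of $1/2$ with $d^{(i)}\le d^{(i-1)}n_i^{-3}$. For $i\ge1$, divide $(2^{-i},2^{1-i}]$ into cells of length $2d^{(i)}$, which we call the cells of level $i$. In each cell, select one half by an independent fair coin. Let $F$ have density $p$ equal to $2$ on the selected halves and $0$ elsewhere.

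On the right half of each cell of level $i$, exactly one of $p(x)$ and $p(x-d^{(i)})$ is nonzero. Hence $1-e^{-R(d^{(i)})}\ge2^{-i-1}$. The triangle inequality for the Hellinger distance gives $\cB\ge(1-e^{-R})/2$. So $\cB(d^{(i)})\ge2^{-i-2}\ge1/\log n_i$ for every outcome of the coins.

Condition on the coins of the levels below $i$. Let $\bar p$ equal $1$ on $(0,2^{1-i}]$ and $p$ elsewhere. Averaged over the remaining coins, a sample of size $n_i$ from $p$ can be coupled with one from $\bar p$, unless two observations fall into the same cell of level at least $i$. This has probability at most $n_i^2d^{(i)}$.

Moreover, $\TV(\bar p)\le4/d^{(i-1)}$. So shifting $\bar p$ by $d^{(i)}$ moves its law by at most $2d^{(i)}/d^{(i-1)}$ in total variation distance. The averages of $\p_{0,i}$ and $\p_{1,i}$ over the coins are therefore at total variation distance at most
\[
2n_i^2d^{(i)}+2n_id^{(i)}/d^{(i-1)}\le4/n_i .
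\]
Thus the sum of the two error probabilities has mean at least $1-4/n_i$. It is bounded by $2$, so by Fatou's lemma its upper limit has mean at least one. Some outcome of the coins therefore has the required property. \qed

\end{document}
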